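# Thin monodromy for almost all Calabi–Yau complete intersections

Claude

*Autonomous unpublished manuscript*

**Introduction and statement of the theorem.** Griffiths and Schmid asked (cf. [GS]) whether the monodromy group of a family of varieties has finite index in the group of integral points of its Zariski closure. The group is called *arithmetic* if it does and *thin* otherwise. Both cases occur. Sarnak (cf. [Sa]) raised the question of how common thinness is, in particular among the hypergeometric families of Calabi–Yau manifolds. In this paper we answer it for the mirrors of Calabi–Yau complete intersections in projective space: almost all of them have thin monodromy.

Let $d_1,\dots,d_r\ge2$, $n=\sum(d_i-1)$ and $N=n+r$. A smooth complete intersection $X\subset\mathbf P^{N-1}$ with these degrees is a Calabi–Yau manifold of dimension $n-1$. The multidegrees in this dimension therefore correspond to the $p(n)$ partitions of $n$. The Picard–Fuchs operator of the mirror family is
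$$\Theta^n-z\prod_{i=1}^r\prod_{j=1}^{d_i-1}\Big(\Theta+\frac j{d_i}\Big),\qquad \Theta=z\frac d{dz}\tag{1}$$
(cf. [LT] for threefolds, and [BvS]). Let $\Gamma$ be its monodromy group.

For $n=4$, Brav and Thomas [BT] proved that $\Gamma$ is thin for the types $(5)$, $(2,4)$, $(2,2,3)$ and $(2,2,2,2)$, and Singh [Si] proved that it is arithmetic for $(3,3)$. Hypergeometric groups with $n=5$ and $n=6$ were treated case by case in [BN] and [BDN], and the symplectic list for $n=6$ was completed in [RTTW]. Infinite families of thin hypergeometric groups have been constructed in $Sp_4(\mathbf R)$ ([FF]) and in signature $(n-1,1)$ ([FMS]). None of these results applies to (1) when $n>6$.

**Theorem.** *Let $n\ge4$. For all but $O(p(n)/\log^2n)$ of the $p(n)$ multidegrees, $\Gamma$ is the free product of the cyclic groups generated by the local monodromies at $z=0$ and $z=1$. For these multidegrees $\Gamma$ is $\mathbf Z*\mathbf Z$ if $n$ is even and $\mathbf Z*\mathbf Z/2$ if $n$ is odd, and $\Gamma$ is thin. The same holds for the intersection of $n$ quadrics, for every $n\ge4$.*

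As in [BT] and [FF], the free product comes from ping-pong on convex cones. Our cones are built from the inequalities satisfied by Hilbert series of Koszul algebras (cf. [PP]). The coordinate ring of a typical $X$ is not Koszul, but we show that its Hilbert series satisfies these inequalities.

Inequalities between power series are meant coefficientwise, and $|f|$ is the series of absolute values of the coefficients of $f$.

**A model for the monodromy group.** The Hilbert series of $X$ is
$$h(t)=\sum h_kt^k=\frac{q(t)}{(1-t)^n},\qquad q(t)=\prod_i(1+t+\dots+t^{d_i-1}),$$
and $h_1=N$. Put $\epsilon=(-1)^{n-1}$. The Hilbert polynomial $P$ has degree $n-1$ and satisfies $P(k)=h_k$ for $k\ge1$, $P(-k)=\epsilon P(k)$ and $P(0)=1+\epsilon$.

On $V=\mathbf R[x]/(x-1)^n$ the formula $\chi(x^i,x^j)=P(j-i)$ defines a nondegenerate $\epsilon$-symmetric form. Let $v=1$, let $A$ be multiplication by $x$, and put
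$$\ell(y)=\chi(v,y),\qquad Ty=y-\ell(y)v .$$
These are the actions on $K$-theory of tensoring by $\mathcal O(1)$ and of the twist by $\mathcal O_X$ (cf. [Ho]). Both $A$ and $T$ preserve $\chi$ and the lattice $\mathbf Z[x]/(x-1)^n$. The map $T$ is a transvection if $\epsilon=-1$ and a reflection if $\epsilon=1$. Moreover
$$\det(1-tAT)=(1-t)^nh(t)=q(t).$$
By Levelt's theorem ([BH], Theorem 3.5), two invertible matrices which differ by rank one and have no common eigenvalue are determined up to simultaneous conjugation by their characteristic polynomials. Hence $\Gamma=\langle A,T\rangle$.

Every nonzero power of $A$ is a single Jordan block. So $\Gamma$ is primitive and infinite modulo scalars, and by [BH], Theorem 6.5, its Zariski closure is the full isometry group $G$ of $\chi$. The subspace $(x-1)^{\lceil n/2\rceil}V$ is isotropic, so $G$ has real rank $\lfloor n/2\rfloor\ge2$, and its Lie algebra is simple. The lattice $G(\mathbf Z)$ therefore has property (T) (cf. [BHV]), and none of its subgroups of finite index maps onto $\mathbf Z$. It follows that $\Gamma$ is thin whenever $\Gamma=\langle A\rangle*\langle T\rangle$.

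**A method for multiplying series.** A *system* is a real vector space with a vector $p$, a linear form $\ell$, and two operators $S,U$ such that
$$Sx+Ux=\ell(x)p.$$
We call $S$ and $U$ *letters*, a possibly empty product $W$ of letters a *word*, and $\ell(x)$ the *mass* of $x$. For a letter $\alpha$ put
$$h_\alpha(t)=1+\sum_{c\ge1}\ell(\alpha^{c-1}p)t^c .$$
We call $h_S$ the series of the system. Every series with constant term $1$ occurs: take the backward shift on $\mathbf R[[t]]$ for $S$, the constant term for $\ell$, and $p=(h_S-1)/t$.

Eliminating $U$ shows that the numbers $\ell(Wp)$ depend only on $h_S$. They are its ribbon Schur functions. We call the series *ribbon positive* if they are all nonnegative.

The *product* of an ordered list of systems is their direct sum, with $p=(p_j)$, $\ell=\sum\ell_j$ and
$$(Sx)_j=S_jx_j+p_j\sum_{i<j}\ell_i(x_i),\qquad (Ux)_j=U_jx_j+p_j\sum_{i>j}\ell_i(x_i).$$
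Fix a letter $\alpha$ and a vector $x$, and reverse the numbering of the factors if $\alpha=U$. Let $G_{j,c}$ be the total mass of the first $j$ components of $\alpha^cx$. Put $G_j=\sum_c G_{j,c}t^c$ and $O_j=\sum_c\ell_j(\alpha_j^cx_j)t^c$. Then
$$(\alpha^cx)_j=\alpha_j^cx_j+\sum_{i<c}G_{j-1,i}\,\alpha_j^{c-1-i}p_j,\qquad G_j=O_j+h_{j,\alpha}G_{j-1}.\tag{2}$$
Taking $x=p$ gives $h_\alpha=\prod_j h_{j,\alpha}$.

We use two systems on $\mathbf R$, both with $\ell(x)=x$. The system $(S,U,p)=(1,0,1)$ has $h_S=1/(1-t)$ and $h_U=1+t$. The system $(1,1,2)$ has $h_S=h_U=Q$, where
$$Q=\frac{1+t}{1-t}.$$

**Constructing the cones.** We prove the following criterion.

**(A)** *If $h/Q^4$ is ribbon positive, then $\Gamma=\langle A\rangle*\langle T\rangle$.*

The space $V$, with $S=A$, $U=-AT$ and $p=Av$, is a system with series $h$. Call $p$, $(S-1)p$ and $(U-1)p$ the *seeds*. Let $\mathcal F$ be the set of images of seeds under words, and let $\mathcal L$ be the set of linear forms $\ell W$, $\ell(S-1)W$, $\ell(U-1)W$. For a letter $\alpha$, an *$\alpha$-start* is either a seed or a vector $\beta f$ with $f\in\mathcal F$ and $\beta$ the other letter.

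**Step 1.** We claim that $N\ge8$, that $\ell\ge0$ on $\mathcal F$, and that for every $\alpha$-start $f$ and every $c\ge0$
$$\ell(\alpha^{c+1}f)\ge\ell(\alpha^cf)+\ell(f),\qquad \ell((\alpha-1)p)\ge2N+1.\tag{3}$$
These assertions depend only on $h$. So we may check them in the product of five systems with series $Q,Q,h/Q^4,Q,Q$. By symmetry we take $\alpha=U$.

Let $K$ consist of the vectors whose four outer coordinates are nonnegative and whose middle component lies in the convex cone generated by the vectors $Wp_3$. Both letters preserve $K$, we have $p\in K$, and $\ell\ge0$ on $K$. In particular $N=8+\ell_3(p_3)\ge8$. Also
$$(U-1)p=\big(2(N-2),\ 2(N-4),\ U_3p_3+3p_3,\ 4,\ 0\big),$$
and symmetrically for $(S-1)p$. Hence $\mathcal F\subset K$, and $\ell((U-1)p)\ge4(N-2)\ge2N+1$.

Suppose $x\in K$ is supported in the $j$-th factor. By (2), the series $\sum\ell(U^cx)t^c$ equals $x_1/(1-t)$ if $j=1$, and $x_2Q/(1-t)$ if $j=2$. If $j\ge3$ it is $Q^2$ times a nonnegative series with constant term $\ell(x)$. Therefore, for all $x\in K$,
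$$\ell(U^{c+1}x)-\ell(U^cx)\ge2(\ell(x)-x_1).$$
Finally $x_1\le\ell(x)/2$ for every $U$-start $x$. For the seeds this follows from the formulas above, and for $x=Sf$ we have $x_2=f_2+2f_1\ge x_1$. This proves (3).

**Step 2.** We return to $V$. Put $\epsilon_U=1$ and $\epsilon_S=\epsilon$. For distinct letters $\alpha,\beta$, the definition of $T$ gives
$$\chi(\alpha f,\alpha y)=\chi(f,y),\qquad \epsilon_\alpha\chi(\alpha f,\beta y)=\ell(f)\ell(y)-\epsilon_\alpha\chi(f,y).\tag{4}$$
Let $C$ be the convex cone of vectors $y$ satisfying
$$|\chi(p,y)|\le\ell(y),\qquad \lambda(y)\ge0\quad(\lambda\in\mathcal L),\tag{5}$$
and, for every letter $\alpha$, every $\alpha$-start $f$ and every $c\ge0$,
$$-\ell(f)\ell(y)\le\epsilon_\alpha\chi(\alpha^{c+1}f,y)\le\big(\ell(\alpha^cf)+\ell(f)\big)\ell(y).\tag{6}$$
Then
$$|\chi(f,y)|\le\ell(f)\ell(y)\qquad(f\in\mathcal F,\ y\in C).\tag{7}$$
If $f$ is not a seed, this follows from (6) and (3). For $f=p$ it follows from (5). For $f=(\alpha-1)p$, (5) and (6) bound the left side by $(2N+1)\ell(y)$, and (3) applies.

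We show that both letters preserve $C$. Let $y\in C$ and let $\beta$ be a letter. Then $\ell(\beta y)\ge\ell(y)=|\chi(p,\beta y)|$, so $\beta y$ satisfies (5).

For (6), put $f'=\alpha^cf$ and $J=[-\ell(f),\ \ell(f')+\ell(f)]$. We have $\epsilon_\alpha\chi(f',y)\in\ell(y)J$, by (7) if $c=0$, and by (6) and (3) if $c>0$. The interval $J$ contains $0$ and is symmetric about $\ell(f')/2$. So (4) gives
$$\epsilon_\alpha\chi(\alpha f',\beta y)\in\ell(y)J\subset\ell(\beta y)J.$$

**Step 3.** Replacing $\chi$ by its transpose and $A$ by $A^{-1}$ replaces $T$ by $T^{-1}$ and leaves $h$ unchanged. We mark the resulting objects with a minus sign; thus $\ell^-(y)=\chi(y,v)$. We claim that $p\in C$, and that for $y\in C^-$ and $a=\ell^-(y)$
$$z=A(av\pm y)\in C,\qquad \ell(z)\ge(N-1)a.\tag{8}$$

Since the letters are isometries,
$$\ell(\alpha_k\cdots\alpha_1Ax)=\chi(\alpha_1^-\cdots\alpha_k^-p^-,x).$$
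So for every $\lambda\in\mathcal L$ there is $f\in\mathcal F^-$ with $\lambda(Ax)=\chi(f,x)$ for all $x$. By (7) for $C^-$,
$$\lambda(z)=a\ell^-(f)\pm\chi(f,y)\ge0 .$$
Also $\ell(z)=aN\pm\chi(p^-,y)\ge(N-1)a$ and $|\chi(p,z)|\le3a$. Thus $z$ satisfies (5).

Now let $f\in\mathcal F$. In the same way, $\chi(x,f)=\lambda^-(S^-x)$ for some $\lambda^-\in\mathcal L^-$, and $\lambda^-(p^-)=\ell(f)$. The form $\lambda^-$ is nonnegative on $S^-y$ and on $U^-y$, and the sum of these two vectors is $ap^-$. Hence $0\le\chi(y,f)\le a\ell(f)$. Direct calculation gives
$$\epsilon\chi(Sf,z)=a\ell(f)\pm\chi(y,f),\qquad \chi(Uf,z)=a\ell(f)\pm\epsilon\big(a\ell(f)-\chi(y,f)\big).$$
Both numbers lie between $0$ and $2a\ell(f)\le\ell(f)\ell(z)$, so $z$ satisfies (6). This proves (8). The same calculation with $y=0$ and $a=1$ gives $p\in C$.

**Step 4.** Let
$$g=A^{\sigma_j}T^{k_{j-1}}A^{\sigma_{j-1}}\cdots T^{k_1}A^{\sigma_1},$$
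where $j\ge1$, $\sigma_i=\pm1$, and $k_i\ne0$ whenever $\sigma_{i+1}\ne\sigma_i$. If $\epsilon=1$ we allow only $k_i=0,1$. In either case $T^kx=x-k\ell(x)v$.

We show by induction on $j$ that one of $\pm gv$ lies in $C$ (if $\sigma_j=1$) or in $C^-$ (if $\sigma_j=-1$), with mass at least $N$. For $j=1$ the vector is $p$ or $p^-$. For the inductive step we may assume $\sigma_j=1$ by symmetry.

If $\sigma_{j-1}=1$, use Step 2 and the identity $AT^k=(1-k)S-kU$. Up to sign, this is a nonzero combination of $S$ and $U$ with nonnegative integer coefficients. If $\sigma_{j-1}=-1$, then up to sign $AT^ky=z+(|k|-1)ap$ with $z$ as in (8), and Step 3 applies.

Thus $|\chi(v,gv)|\ge N>|\chi(v,v)|$, so $g\notin\langle T\rangle$. This proves (A).

**A reduction to one power series.** Suppose that $d_1=\dots=d_5=2$. Put $m_0=\lceil n/\log^2n\rceil$ and
$$F(t)=\frac{(1+t)^{m_0}}{\prod_{i>5}\big(1-(-t)^{d_i}\big)}.\tag{9}$$

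**(B)** *If $n$ is sufficiently large, $r\le m_0$ and $F\ge0$, then $h/Q^4$ is ribbon positive.*

Choose integers $m$ and $L$ with $m_0\le m\le m_0+3$ and $4L+m=n-4$. For large $n$ we have $L\ge12m$. Put $q_0=q/(1+t)^4$ and
$$b_S=(1-t)^{-L},\quad b_U=(1+t)^L,\quad H_S=\frac{q_0(t)}{(1-t)^m},\quad H_U=\frac{(1+t)^m}{q_0(-t)}.$$
The series $(1-t)H_U$ is $F$ times a nonnegative power of $1+t$. Hence the coefficients $E_c$ of $H_U$ satisfy $1=E_0\le E_1\le\cdots$.

The space of polynomials $y(t)$ of degree less than $n-4$ is a system, with $\ell(y)=y(0)$ and
$$Sy=\frac{y-y(0)(1-t)^m}t,\qquad Uy=\frac{y(0)q_0-y}t,\qquad p=\frac{q_0-(1-t)^m}t .$$
Here $S$ and $-U$ are the steps of power series division by $(1-t)^m$ and by $q_0$. It follows that $h_\alpha=H_\alpha$ for this system.

Write $w=(1-t)^{-m}=\sum w_kt^k$, so that $w_{j+k}\le w_jw_k$. Use the norm $\|y\|=\max|y_k|/w_k$. We claim that for both letters
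$$|\ell(y)|\le\|y\|,\qquad\|p\|\le2m,\qquad\|\alpha\|\le2m,\qquad\sum_c\|\alpha^c\|t^c\le b_\alpha H_\alpha.\tag{10}$$

**Step 1.** Let $g$ be $(1-t)^m$ if $\alpha=S$, and $q_0$ if $\alpha=U$. It is a product of at most $m$ factors, and each factor and its inverse have coefficients $0,\pm1$. So $|g|\le w$ and $|1/g|\le w$. This gives the first three bounds in (10).

The $k$-th coefficient of $\pm\alpha^cy$ is
$$y_{k+c}-\sum_{j<c}g_{k+c-j}\,(y/g)_j .$$
With $\bar w=\sum_{k\le n}w_kt^k$, we obtain
$$\sum_c\|\alpha^c\|t^c\le\bar w+(\bar w-1)\,\bar w\,|1/g|\le\bar w^2\,|1/g|\le w^3.\tag{11}$$
Since $3m\le L$, this proves (10) for $S$. For $U$ it proves the bound in degrees $c\le L-3m$, because there $\binom{3m+c-1}c\le\binom Lc$.

**Step 2.** Let $c>L-3m$. Put $s=\lfloor L/2\rfloor\le c$ and $\tilde q(t)=q_0(-t)$. Call a polynomial *small* if the sum of the absolute values of its coefficients is $n^{O(m)}$. Then $\bar w$ and $\tilde q$ are small, and so is the truncation $Z$ of $1/\tilde q$ modulo $t^s$.

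On the disc $|1+t|\le1/(2n)$ the powers $(-t)^j$ with $j\le n$ have positive real part, so $\tilde q$ has modulus at least $1$ there. By Cauchy's estimate, the Taylor polynomial $B$ of $1/\tilde q$ at $t=-1$, of degree less than $m$, is small.

The polynomials $D=(1-B\tilde q)/(1+t)^m$ and $R=(1-Z\tilde q)/t^s$ are small as well. For $D$ this follows from $\deg D<n$ and $|D|\le|1-B\tilde q|\,w$. Now
$$1/\tilde q=Z+t^sR/\tilde q=Z+t^sRB+t^sRD\,H_U .$$
By (11) and the monotonicity of $E_c$, we get $\|U^c\|\le n^{O(m)}E_{c-s}$. Since $m\log n=o(L)$, this is at most $\binom LsE_{c-s}$ for large $n$. So (10) holds.

**Step 3.** Take the product of five systems, with the system above in the middle. Each of the other four is the product of $L$ copies of $(1,0,1)$. It has $h_\alpha=b_\alpha$, and both letters preserve its nonnegative orthant. The series of the whole product is $b_S^4H_S=h/Q^4$.

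Given a letter $\alpha$, number the factors as in (2). Call $x$ *ready for $\alpha$* if its four outer components are nonnegative and $\|x_3\|\le\mu/2$, where $\mu=\ell_1(x_1)$. The vector $p$ is ready for both letters. It suffices to prove that if $x$ is ready for $\alpha$ and $c\ge1$, then $x'=\alpha^cx$ has nonnegative mass and is ready for the other letter.

By (2) we have $G_2\ge\mu b_\alpha$, and by (10)
$$|O_3|\le\tfrac12\mu\, b_\alpha H_\alpha\le\tfrac12G_2H_\alpha.$$
Hence $G_3\ge\frac12G_2H_\alpha\ge0$ and $G_4\ge\frac12G_2H_\alpha b_\alpha$. By (2), the outer components of $x'$ are nonnegative and $G_5\ge0$.

Let $M$ be the coefficient of $t^{c-1}$ in $G_2H_\alpha b_\alpha$. Since $G_5-G_4\ge(b_\alpha-1)G_4\ge LtG_4$, we have $\ell_5(x_5')\ge LM/2$. On the other hand, (2) and (10) give
$$\|x_3'\|\le m\mu\|\alpha_3^{c-1}\|+2m\sum_{i<c}G_{2,i}\|\alpha_3^{c-1-i}\|\le3mM\le\tfrac12\ell_5(x_5').$$
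Changing the letter reverses the numbering, so $x'$ is ready for the other letter. This proves (B).

**Estimating the coefficients.** Call a multidegree *$\eta$-regular* if it has the following three properties.

1. At least five degrees equal $2$, and $n^{1/2-\eta}\le r\le n^{1/2+\eta}$.
2. For every $\kappa\ge0$, the number of even $d_i\le n^\kappa$ and the number of odd $d_i\le n^\kappa$ both differ from $\min(\kappa,\frac12)\,r$ by at most $\eta r$.
3. No integer $a\ge3$ divides more than $2r/5$ of the degrees.

**(C)** *There is $\eta\in(0,\frac14)$ such that $F\ge0$ for every $\eta$-regular multidegree with $n$ sufficiently large.*

We use the saddle point method (cf. [Ha]). If (C) fails, there is a sequence of $\eta$-regular multidegrees with $\eta\to0$ and $n\to\infty$, and of indices $c$, for which the coefficient $F_c$ is negative. All limits are taken along this sequence, and we pass to subsequences freely. We write $m$ for $m_0$ and discard the five quadrics, which changes each count by $o(r)$.

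Since $r=o(m)$, the series $F(t/m)$ tends to $e^t$ coefficientwise. Hence $c\to\infty$.

Put $\psi(u)=\log F(e^{-u})$ for $\operatorname{Re}u>0$. As $F$ has a pole at $t=1$, there is $\delta>0$ with $\psi'(\delta)=-c$. Put $\rho=e^{-\delta}$. Then
$$F_c=\frac{F(\rho)}{2\pi\rho^c}\int_{-\pi}^\pi e^{\Phi(\theta)}d\theta,\qquad\Phi(\theta)=\psi(\delta-i\theta)-\psi(\delta)-ic\theta,$$
and $\Phi(0)=\Phi'(0)=0$. We obtain a contradiction by finding $Y>0$ such that
$$\sqrt Y\int_{-\pi}^\pi e^{\Phi(\theta)}d\theta\to\sqrt{2\pi}.\tag{12}$$
Sums over $d$ below run over the degrees with multiplicity. We have
$$\psi''(u)=\frac m{4\cosh^2(u/2)}+\sum_{d\text{ even}}\frac{d^2}{4\sinh^2(du/2)}-\sum_{d\text{ odd}}\frac{d^2}{4\cosh^2(du/2)}.\tag{13}$$

**Step 1.** Suppose $\delta\ge n^{-1/5}$, and put $Y=m\rho/(1+\rho)^2$. On the line $\operatorname{Re}u=\delta$, the two sums in (13) together have modulus at most $r\rho/(1-\rho)^2=o(Y)$. Similarly $c=m\rho/(1+\rho)+o(Y)$, so $Y\to\infty$.

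Hence $\Phi(x/\sqrt Y)\to-x^2/2$ for fixed $x$. For $|\theta|\le\pi$ we also have
$$\operatorname{Re}\Phi(\theta)\le-2Y\sin^2(\theta/2)+o(Y)\theta^2\le-Y\theta^2/10.$$
Dominated convergence gives (12).

**Step 2.** From now on $\delta<n^{-1/5}$. Let $\nu$ be the number of even $d\le1/\delta$, so that $\nu\ge(\frac15+o(1))r$. Put $Y=m/4+\nu/\delta^2$.

In the sector $|\arg\xi|\le\pi/4$, the functions $\xi^2/\sinh^2\xi$ and $\xi^2/\cosh^2\xi$ are bounded. They tend to $0$ at infinity, and to $1$ and $0$ respectively at the origin. By property 2, an interval whose endpoints have bounded ratio contains only $o(r)$ degrees. So (13) gives
$$\psi''(u)=m/4+\nu/u^2+o(Y)$$
uniformly for $u=\delta-i\theta$ with $|\theta|\le\delta$. In this range, therefore,
$$\Phi(\theta)=-\frac{m\theta^2}8-\nu\Big(\log\big(1-\frac{i\theta}\delta\big)+\frac{i\theta}\delta\Big)+o(Y)\theta^2,$$
and $\operatorname{Re}\Phi(\theta)\le-Y\theta^2/10$. Since $Y\delta^2\ge\nu\to\infty$, we again have $\Phi(x/\sqrt Y)\to-x^2/2$. The range $|\theta|\le\delta$ thus contributes $\sqrt{2\pi}+o(1)$ to (12).

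For $\delta\le\theta\le\pi$ put $\Delta=-\operatorname{Re}\Phi(\theta)$ and $\Lambda=\log(2\theta/\delta)$. Since $Y\le2n/\delta^2$, the rest of the integral is negligible once we show that, for large $n$,
$$\Delta\ge n^{1/3}\Lambda.\tag{14}$$
We check this along an arbitrary sequence of values of $\theta$.

**Step 3.** The numerator of $F$ contributes at least $m\theta^2/30$ to $\Delta$. An even degree and an odd degree contribute, respectively,
$$\frac12\log\Big(1+\frac{\sin^2(d\theta/2)}{\sinh^2(d\delta/2)}\Big)\qquad\text{and}\qquad\frac12\log\Big(1-\frac{\sin^2(d\theta/2)}{\cosh^2(d\delta/2)}\Big).$$
The first is nonnegative, and it is at least $\max(\Lambda-1,\frac14)$ if $d\le1/\theta$. The second is at least $\log\tanh(d\delta/2)\ge-\log(1+2/(d\delta))$. If $d\le1/\theta$, the second is also at least $-(d\theta)^2$, and by property 2 the sum of these $(d\theta)^2$ is $o(r)$. Let $\nu'$ be the number of even $d\le1/\theta$. Then
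$$\Delta\ge\frac{m\theta^2}{30}+\nu'\max\big(\Lambda-1,\tfrac14\big)-\sum_{d\text{ odd},\ d>1/\theta}\log\Big(1+\frac{e^\Lambda}{d\theta}\Big)-o(r).\tag{15}$$

Suppose first that $\Lambda\le100\log n$. We may assume that $\Lambda/\log n\to\lambda$ and $\log(1/\theta)/\log n\to\kappa\in[0,\infty]$. If $\kappa<\frac14$, the first term of (15) exceeds $r\log n$ by a positive power of $n$, and (14) follows.

If $\kappa\ge\frac14$, then $\nu'\ge(\frac14+o(1))r$. Put $\gamma=1/100$. At most $(\gamma+o(1))r$ terms of the sum have $d\theta\le n^\gamma$, and each of them is at most $\Lambda+1$. There are at most $(\frac14-\gamma+o(1))r$ other terms, each at most $\log(1+e^\Lambda n^{-\gamma})$.

If $\lambda=0$, these other terms are $o(1)$. Since $\max(\Lambda-1,\frac14)\ge(\Lambda+1)/9$, we get
$$\Delta\ge\big(\tfrac1{36}-\gamma+o(1)\big)\,r\,(\Lambda+1).$$
If $\lambda>0$, we get
$$\frac\Delta{r\log n}\ge\frac\lambda4-\gamma\lambda-\big(\tfrac14-\gamma\big)\max(\lambda-\gamma,0)+o(1)=\big(\tfrac14-\gamma\big)\min(\lambda,\gamma)+o(1).$$
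Both bounds imply (14).

**Step 4.** Suppose now that $\Lambda>100\log n$. Note that $\log(1/\delta)\ge\Lambda-2$. Put $t=\rho e^{i\theta}$.

If $\theta\le1/(n+1)$, the sum in (15) is empty and (14) follows. If $\pi-\theta\le n^{-2}$, then $|1+t|\le1$ and every quotient $(1-(-t)^d)/(1+t)$ has modulus at least $1$, so $|F(t)|\le1$. Since $F(\rho)\ge2^{-r}\prod_{d\text{ even}}(d\delta)^{-1}$, (14) follows again.

In the remaining case put $\tau=-e^{i\theta}$, and call $d$ *resonant* if $|1-\tau^d|<n^{-3}$. For such $d$, the point $\tau$ is within angle $n^{-3}$ of a $d$-th root of unity. Distinct roots of unity of order at most $n+1$ are at least $2\pi/(n+1)^2$ apart in angle. So this root is the same for all resonant $d$, and by the restrictions on $\theta$ it is not $\pm1$. By property 3, at most $2r/5$ degrees are resonant.

For a nonresonant degree we have $|1-(-t)^d|\ge n^{-3}/2$. The contribution of a degree to $\Delta$ is therefore bounded below as follows.

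| | $d$ even | $d$ odd |
|---|---|---|
| resonant | $0$ | $-\log(1/\delta)$ |
| nonresonant | $\log(1/\delta)-5\log n$ | $-5\log n$ |

Adding these, we obtain
$$\Delta\ge\big(\tfrac12-\tfrac25+o(1)\big)\,r\log(1/\delta)-5r\log n\ge\big(\tfrac1{20}+o(1)\big)\,r\Lambda .$$
This proves (14), and hence (C).

**Counting the multidegrees.** The last ingredient is a second moment calculation of a familiar kind (cf. [EL], [Fr]).

**(D)** *For fixed $\eta>0$, all but $O(p(n)/\log^2n)$ multidegrees are $\eta$-regular.*

Choose a partition of $n$ uniformly, and let $X_k$ be the multiplicity of the part $k$, that is, of the degree $k+1$. For $k\ne l$ and $i,j\ge0$,
$$\Pr(X_k\ge i,\ X_l\ge j)=p(n-ik-jl)/p(n).$$
Put $\sigma=\sqrt{6n}/\pi$. The formula
$$p(n)=\big(1+O(n^{-1/2})\big)\frac{e^{\pi\sqrt{2n/3}}}{4\sqrt3\,n}$$
of [HR] gives $p(n-x)/p(n)=(1+O(n^{-1/6}))e^{-x/\sigma}$ for $x\le n^{2/3}$. For larger $x$ the ratio is $O(\exp(-n^{1/6}))$, by monotonicity.

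For a set $I$ of positive integers put $X_I=\sum_{k\in I}X_k$. Its first two moments agree with those for independent geometric variables with ratios $e^{-k/\sigma}$, up to a factor $1+O(n^{-1/6})$ and an additive error $O(n^{-2})$. With $\mu_I=\sum_{k\in I}(e^{k/\sigma}-1)^{-1}$, this gives
$$\mathbf E X_I=(1+o(1))\mu_I+o(1),\qquad\operatorname{Var}X_I=O\Big(\sum_{k\in I}\frac n{k^2}+n^{-1/6}\mu_I^2+n^{-2}\Big),$$
uniformly in $I$.

Put $r_0=\sigma\log\sigma$. For the set of all positive integers, $\mu_I\sim r_0$ and $X_I=r$. If $I$ is the part of a residue class modulo a fixed $a$ lying below $n^\kappa$, then
$$\mu_I=\big(\tfrac2a\min(\kappa,\tfrac12)+o(1)\big)r_0.$$
All the variances are $O(n)=O(r_0^2/\log^2n)$. Apply Chebyshev's inequality to a sufficiently fine finite set of values of $\kappa$, and use monotonicity between them. This gives property 2 and the bounds on $r$, outside a set of probability $O(1/\log^2n)$. Also $\Pr(X_1<5)=O(n^{-1/6})$.

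For property 3, take $I=\{ja-1:j\ge1\}$ with $3\le a\le n+1$. By convexity, $e^{(ja-1)/\sigma}-1\ge\frac a2(e^{j/\sigma}-1)$. Hence $\mu_I\le(2+o(1))r_0/a$ and $\operatorname{Var}X_I=O(n/a^2)$, uniformly in $a$. For $a=3,4,5$ we have $\mu_I\sim r_0/a$. So $\mu_I\le(\frac13+o(1))r_0$ for every $a\ge3$. Chebyshev's inequality, summed over $a$, completes the proof of (D).

By (D), (C) and (B), the series $h/Q^4$ is ribbon positive for all but $O(p(n)/\log^2n)$ multidegrees. For $n$ quadrics it equals $Q^{n-4}$, which is ribbon positive because its product system has nonnegative entries. The Theorem now follows from (A). $\blacksquare$

**Further cases.** The criteria (A) and (B) also give explicit examples. Suppose that $n$ is large, that $r\le n/\log^2n$, and that the number of quadrics exceeds the number of odd degrees by at least five. For odd $d$,
$$\frac{1+t}{(1-t^2)(1+t^d)}=\frac{1+t+\dots+t^{d-1}}{1-t^{2d}}\ge0 .$$
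Pairing each odd degree with a quadric gives $F\ge0$, so $\Gamma$ is a free product and is thin.

We do not classify the exceptional multidegrees. Criterion (A) divides $h$ by the series of four quadrics, and we have applied it only when at least four quadrics are present. The example $(3,3)$ shows that some hypothesis on the degrees is necessary.
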